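\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}

\title[Quasiconcavity in convex rings]{A necessary and sufficient condition for\\ quasiconcavity in convex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which fully nonlinear elliptic equations have quasiconcave solutions in all convex rings. The answer is one explicit convexity condition. It is also equivalent to the constant rank theorem, and to the subsolution property of quasiconcave envelopes. As an application, we list all weighted, Riemannian and reversible Finsler $p$-capacities in dimension $n\ge3$ whose potentials are always quasiconcave. The list contains an exceptional infinite-dimensional family at $p=n+1$.
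\end{abstract}

\maketitle

\section{Introduction}

A classical question asks whether a solution of an elliptic equation in a convex ring, constant on each boundary component, has convex level sets. Two methods are available. The microscopic method proves that the second fundamental form of convex level sets has constant rank, and then deforms the ring; see \cite{CF,Kor,BG,BGMX}. The macroscopic method proves that the quasiconcave envelope of a solution is a subsolution, and then applies a comparison principle; see \cite{CoS,BLS}. The early history is described in Kawohl's book \cite{Kaw}.

The answer is affirmative for harmonic functions (Gabriel \cite{Gab}), for $p$-harmonic functions (Lewis \cite{Lew}), for a class of semilinear equations (Caffarelli and Spruck \cite{CS}) and for a class of rotation invariant quasilinear equations (Korevaar \cite{Kor}). A general sufficient condition for fully nonlinear equations was found by Bianchini, Longinetti and Salani \cite{BLS}, and Bian, Guan, Ma and Xu \cite{BGMX} derived a constant rank theorem from it. In the other direction, there are semilinear counterexamples \cite{MS,HNS}, and Qin \cite{Qin} has recently shown that Lewis' theorem fails for the Gaussian $p$-capacity. These sufficient conditions and individual counterexamples do not tell us which equations have the property, or whether the two methods can miss some of them. In this paper we answer both questions.

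Let $n\ge2$, let $U\subset\R^n$ be a convex open set and let $I$ be an open interval. We consider
\begin{equation}\label{eq}
F[u]:=F(x,u,Du,D^2u)=0,
\end{equation}
where $F(x,t,\xi,M)$ is $C^\infty$ for $x\in U$, $t\in I$, $\xi\ne0$ and $M$ symmetric. We assume throughout that
\begin{equation}\label{H}
F_M>0,\qquad F_t\le0,\qquad
\lambda\mapsto F(x,t,\xi,M+\lambda\,\xi\otimes\xi)\ \text{always has a zero}.
\end{equation}
The last requirement is automatic for quasilinear and for uniformly elliptic equations. It allows us to define the \emph{defect} $\D=\D(x,t,\xi,M)$ by
\[
F\bigl(x,t,\xi,M+\D\,|\xi|\,\xi\otimes\xi\bigr)=0 .
\]

A \emph{convex ring} is a set $\Omega=\Omega_0\setminus\overline\Omega_1$, where $\Omega_1\Subset\Omega_0\Subset U$ are convex domains. Let $u\in C(\overline\Omega)\cap C^1(\Omega)$ be of class $C^2$ on $\{Du\neq0\}$. Suppose that $u=t_i\in I$ on $\partial\Omega_i$ and $t_0<u<t_1$ in $\Omega$, and extend $u$ by $t_1$ in $\Omega_1$. We call $u$ \emph{admissible} if
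\begin{equation}\label{hopf}
Du(x)\ne0\quad\text{whenever } x\in\Omega\setminus\conv\{u>u(x)\}.
\end{equation}
This is weaker than the usual hypothesis $Du\ne0$, and in the standard examples it follows from Hopf's lemma (Remark~\ref{rem:hopf}). An admissible $u$ is a \emph{solution}, respectively a \emph{subsolution}, if $F[u]=0$, respectively $F[u]\ge0$, on $\{Du\ne0\}$. Its quasiconcave envelope is
\[
u^*(x)=\max\bigl\{t:\ x\in\conv\{u\ge t\}\bigr\},
\]
and $u$ is quasiconcave if $u^*=u$.

Our condition involves only the jets of a function along a segment contained in one of its level sets. Fix $t\in I$ and orthonormal vectors $e,\nu$, and put $E=\{e,\nu\}^\perp$. A \emph{ruling} consists of \emph{affine} functions of a real variable $s$, defined on an interval,
\[
x(s)=x_0+se\in U,\qquad q(s)>0,\qquad b(s)\in E,\qquad R(s)>0,
\]
where $R(s)$ is a symmetric operator on $E$. Write $|a|_R^2=\ip{R^{-1}a}{a}$, and define a symmetric matrix $M(s)$ by
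\begin{equation}\label{ruling}
-q\,\ip{M\zeta}{\zeta}=|w+\tau b|_R^2+2q'z\tau
\qquad\text{for }\zeta=ze+w+q\tau\nu,\quad w\in E .
\end{equation}
Finally, set
\begin{equation}\label{Gamma}
\Gamma(s)=\D\bigl(x(s),\,t,\,\nu/q(s),\,M(s)\bigr).
\end{equation}
When $n=2$ we have $E=\{0\}$, and $b$ and $R$ are absent. Our main result is the following.

\begin{theorem}\label{T1}
Let $n\ge2$ and let $F$ satisfy \eqref{H}. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every ruling, the function $\Gamma$ is convex.
\item Every admissible solution in every convex ring is quasiconcave.
\item If $u$ is a $C^2$ solution in a connected open subset of $U$, with $Du\ne0$ and $D^2u\le0$ on $(Du)^\perp$, then the second fundamental form of its level sets has constant rank.
\item The quasiconcave envelope of every admissible subsolution is a viscosity subsolution.
\end{enumerate}
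If they hold, admissible solutions have no critical points, and their level sets in $\Omega$ have positive principal curvatures. If they fail, then \textup{(b)} fails for a solution without critical points, in a ring whose boundaries are smooth and positively curved.
\end{theorem}

We say that \eqref{eq} has the \emph{ring property} if (a)--(d) hold. Note that (b) concerns all boundary values $t_0<t_1$ in $I$. For the Laplacian, $\Gamma=q^2\tr R^{-1}+|b|_R^2$, which is convex. For the Gaussian $p$-Laplacian,
\[
\Gamma=\frac{q^2}{p-1}\tr R^{-1}+|b|_R^2+\frac{\ip{x_0}{\nu}}{p-1}\,q^2 .
\]
This is not convex if $\ip{x_0}{\nu}<0$, $q'\ne0$ and $R$ is large, so the theorem of \cite{Qin} follows.

More generally, one may ask which $p$-capacities behave like the Euclidean one. Let $1<p<\infty$, and let $W(x,\xi)>0$ be smooth for $x\in U$, $\xi\ne0$, with
\[
W(x,\lambda\xi)=|\lambda|^pW(x,\xi),\qquad D^2_\xi W>0 .
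\]
The \emph{$W$-capacitary potential} of a ring minimizes $\int_\Omega W(x,Du)\,dx$ with $u=0$ on $\partial\Omega_0$ and $u=1$ on $\partial\Omega_1$. This includes all smooth weights, Riemannian metrics and reversible Finsler metrics. Convexity is still meant in the affine sense. Put $X=(x,1)$ and $\ell=(\xi,-\ip{x}{\xi})$, which are vectors in $\R^{n+1}$.

\begin{theorem}\label{T2}
Let $n\ge3$. The $W$-capacitary potentials of all convex rings in $U$ are quasiconcave if and only if
\[
W(x,\xi)=\rho(X)^{p-n-1}H(\ell)^p,
\]
where $\rho$ and $H$ are smooth, positive and homogeneous of degree one on the open cones generated by the vectors $X$ and $\ell$, and one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho(X)=\ip{k}{X}$ for some $k\in\R^{n+1}$, and $\ip{k}{DH}\equiv0$.
\item $H(\ell)^2=\ip{Q\ell}{\ell}$ and $\rho(X)^2=c\ip{Q^{-1}X}{X}$ for an invertible symmetric matrix $Q$ and a constant $c$.
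\item $p=n+1$, with no further condition on $H$.
\end{enumerate}
\end{theorem}

In projective coordinates and up to a constant factor, (i) is the $p$-energy of a normed space (take $k=e_{n+1}$), and (ii) is the $p$-energy of the sphere or of hyperbolic space. Family (iii) appears to be new.

We also solve the problem for two classes of nonhomogeneous equations.

\begin{theorem}\label{T3}
Let $L\in C^1(\R^n)\cap C^\infty(\R^n\setminus\{0\})$ be superlinear, with $L(0)=0$, $DL(0)=0$ and $D^2L>0$ away from the origin. Then $\dv(DL(Du))=0$ has the ring property if and only if $L=\Psi(H)$ for a norm $H$, not necessarily symmetric, and, when $n\ge3$, the function $\sqrt{\Psi'(r)/(r\Psi''(r))}$ is convex on $(0,\infty)$.
\end{theorem}

\begin{theorem}\label{T4}
On the hemisphere, Euclidean space or hyperbolic space, of curvature $K=1,0,-1$ and with geodesic convexity, consider
\begin{equation}\label{iso}
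u_{\nu\nu}+\beta(|\nabla u|)\,(\Delta u-u_{\nu\nu})=g(u,|\nabla u|),
\end{equation}
where $u_{\nu\nu}$ is the Hessian in the direction $\nabla u/|\nabla u|$. Assume that $\beta(r)>0$ and $g(t,r)$ are smooth for $r>0$, and that $g_t\ge0$. Then \eqref{iso} has the ring property if and only if
\[
\omega_{rr}\ge0\qquad\text{and}\qquad K\omega_r\ge0
\]
hold for $\omega=g/r^2$ and, when $n\ge3$, for $\omega=\sqrt\beta$.
\end{theorem}

For $K=0$, Theorem~\ref{T4} shows that Korevaar's sufficient conditions \cite{Kor} are necessary when $n\ge3$. Harmonic functions on space forms were studied by Ma and Zhang \cite{MZ}, and minimal graphs with $K\ge0$ by Wang and Zhang \cite{WZ}. For minimal graphs $\beta=1+r^2$, so over hyperbolic space the ring property holds if and only if $n=2$.

The proof of Theorem~\ref{T1} rests on a partial Legendre transform of the level sets, after which (a) says that the equation is convex along functions that are affine in the remaining variables. The proof has three stages. First, if (a) fails, we follow the strategy of Qin \cite{Qin}: we prescribe Cauchy data on a convex hypersurface with a point of zero curvature, and perturb. A fixed point argument in a thin ring replaces the Cauchy--Kowalevski theorem, so analyticity is not needed. Second, we deduce (c) from (a), using a strictly concave test function as in \cite{BG,SW}. Third, we deduce (d) from (a) by refining the envelope method of \cite{ALL,BLS}. The inverse variables in \eqref{ruling} go back to these two papers, but we need convexity only along rulings. Necessary and sufficient conditions in a similar spirit are known for parabolic problems \cite{LM,AMZ}.

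Section 2 contains notation and preliminary lemmas. In Section 3 we construct the counterexample. In Section 4 we prove the positive statements and complete the proof of Theorem~\ref{T1}. Theorems~\ref{T2}--\ref{T4} are proved in Section 5.

\section{Preliminaries}

\subsection{Basic notation}

We write $M[\zeta]=\ip{M\zeta}{\zeta}$. The principal curvatures of the level sets of $u$ are the eigenvalues of $-D^2u/|Du|$ on $(Du)^\perp$. By \eqref{H} and the implicit function theorem, $\D$ is smooth and
\begin{equation}\label{Dprop}
\D_M<0,\qquad F\ge0\iff\D\le0,\qquad
\D(x,t,\xi,M-\gamma|\xi|\,\xi\otimes\xi)=\D(x,t,\xi,M)+\gamma .
\end{equation}
In \eqref{ruling} we have $\tau=\ip{\xi}{\zeta}$ with $\xi=\nu/q$. Hence adding $\gamma(s)\tau^2$ to the right side of \eqref{ruling} adds $\gamma(s)$ to $\Gamma(s)$. We need an oblique version of (a).

\begin{lemma}\label{oblique}
Assume \textup{(a)}. Let $|\nu|=1$, $0\ne e\perp\nu$, and $x(s)=x_0+se\in U$. Let $q(s)>0$, $\gamma(s)\in\R$, $b(s)\in\R^k$ and the $k\times k$ matrix $R(s)>0$ be affine in $s$. Let $\pi:\R^n\to\R^k$ and $\alpha:\R^n\to\R$ be linear, with $\pi e=0$, $\pi(\nu^\perp)=\R^k$ and $\alpha(e)=q'$. Define $M(s)$ by
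\begin{equation}\label{obl}
-qM[\zeta]=|\pi\zeta+\tau b|_R^2+2\alpha(\zeta)\tau+\gamma\tau^2,\qquad \tau=\ip{\nu}{\zeta}/q .
\end{equation}
Then $\D(x(s),t,\nu/q(s),M(s))$ is convex in $s$.
\end{lemma}

\begin{proof}[\bf Proof.]
We may assume $|e|=1$. Write $\zeta=ze+w+q\tau\nu$ with $w\in E$. Extend $\pi|_E$ to an isomorphism $(\pi,\pi'):E\to\R^k\times\R^{n-2-k}$, and add $\eps|\pi'w|^2$ to the right side of \eqref{obl}. It becomes
\[
|w+\tau\tilde b|_{\tilde R}^2+2\tau\ip{a}{w}+2q'z\tau+\tilde\gamma\tau^2,
\]
where $a\in E$ is constant and $\tilde R,\tilde b,\tilde\gamma$ are affine. Indeed, $\tilde R$ and $\tilde b$ correspond to $\operatorname{diag}(R,\eps^{-1}\mathrm{Id})$ and $(b+q\pi\nu,0)$ under the isomorphism. The first two terms add up to
\[
|w+\tau(\tilde b+\tilde Ra)|_{\tilde R}^2-\tau^2\ip{a}{2\tilde b+\tilde Ra}.
\]
So we have a ruling, plus $\tau^2$ times an affine function, and the defect is convex. Now let $\eps\to0$.
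\end{proof}

\subsection{Legendre coordinates for the level sets}

Take orthonormal coordinates $x=(z,w,y)\in\R^l\times\R^k\times\R$ in which $u_y>0$, and write the level sets locally as $y=f(z,w,t)$. Their second fundamental form is a positive multiple of $D^2_{(z,w)}f$. If $f_{ww}>0$, put
\[
\eta=f_w,\qquad h(z,\eta,t)=f-\ip{\eta}{w}.
\]
Then $h_t=f_t>0$ and $R:=-h_{\eta\eta}=f_{ww}^{-1}>0$. Conversely, every $h$ with these two signs comes locally from a function $u$. We have
\begin{equation}\label{leg1}
x=(z,\,-h_\eta,\,h-\ip{\eta}{h_\eta}),\qquad Du=(-h_z,-\eta,1)/h_t .
\end{equation}
Let $\zeta=(\dot z,\dot w,\dot y)$ and $\tau=\ip{Du}{\zeta}$. Differentiating $u(z,w,f)=t$ twice gives $-h_tD^2u[\zeta]=D^2f[(\dot z,\dot w,\tau)]$. Since $f=\max_\eta(h+\ip{\eta}{w})$, we obtain
\begin{equation}\label{leg2}
\begin{aligned}
-h_tD^2u[\zeta]&=\max_{\dot\eta}\bigl\{D^2h[(\dot z,\dot\eta,\tau)]+2\ip{\dot\eta}{\dot w}\bigr\}\\
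&=|\dot w+h_{\eta z}\dot z+\tau h_{\eta t}|_R^2+h_{zz}[\dot z]+2\tau\ip{h_{zt}}{\dot z}+h_{tt}\tau^2 .
\end{aligned}
\end{equation}
Taking $\tau=0$, we see that the second fundamental form is congruent to $h_{zz}\oplus R^{-1}$. Define
\[
\E[h]=J\,\D(x,t,Du,D^2u),\qquad J=h_t|Du|=\sqrt{1+|h_z|^2+|\eta|^2}.
\]
This is a smooth function of the $2$-jet of $h$, and \eqref{eq} is equivalent to $\E[h]=0$. By \eqref{Dprop}, $\E[h]-h_{tt}$ does not depend on $h_{tt}$. The operator $\E$ is elliptic. Indeed, if $\dot\eta$ is the maximizer in \eqref{leg2}, then $\zeta\mapsto(\dot z,\dot\eta,\tau)$ is an isomorphism. So a nonzero nonnegative variation of $D^2h$ produces a nonzero nonpositive variation of $D^2u$, and $\D_M<0$.

\begin{lemma}\label{affine}
Assume \textup{(a)}. If $h$ is affine in $z$ for each $(\eta,t)$, then $\E[h]$ is locally convex in $z$.
\end{lemma}

\begin{proof}[\bf Proof.]
Fix $(\eta,t)$ and let $z=z_0+s\theta$ with $\theta\neq0$. Along this line, $h_z$, $h_{\eta z}$, $h_{zt}$ and $J$ are constant, while $h$, $h_\eta$, $h_t$, $R$, $h_{\eta t}$ and $h_{tt}$ are affine. By \eqref{leg1}, $x(s)$ is affine with velocity orthogonal to $Du$, and $Du=\nu/q$ with $\nu$ constant and $q=h_t/J$. Since $h_{zz}=0$, formula \eqref{leg2} divided by $J$ has the form \eqref{obl}, with $JR$ in place of $R$, $\pi\zeta=\dot w+h_{\eta z}\dot z$ and $\alpha(\zeta)=\ip{h_{zt}}{\dot z}/J$. Lemma~\ref{oblique} applies.
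\end{proof}

\subsection{A comparison lemma}

Let $u$ be admissible. The sets $C_t=\conv\{u\ge t\}$ are compact, $C_t\subset\Omega_0$ for $t>t_0$, and $C_{t_1}=\overline\Omega_1$. Thus $u^*$ is upper semicontinuous, $u\le u^*<t_1$ in $\Omega$, and $u^*=u$ on $\partial\Omega$. We call $u^*$ a \emph{viscosity subsolution} if $F[\varphi](x)\ge0$ whenever $\varphi\in C^2$ touches $u^*$ from above at $x\in\Omega$ and $D\varphi(x)\ne0$.

\begin{lemma}\label{comp}
Let $u$ be an admissible solution such that $u^*$ is a viscosity subsolution. Suppose that $Du\neq0$ at every point of $\Omega$ where $u^*-u$ attains its maximum. Then $u^*=u$.
\end{lemma}

\begin{proof}[\bf Proof.]
Otherwise the maximum points form a compact subset of $\Omega$. Let $T\subset\{Du\ne0\}$ be a compact neighborhood of this set. Choose $\alpha$ so large that $\alpha^2F_{M_{11}}+\alpha F_{\xi_1}>0$ on $T$, where the derivatives are evaluated at the jet of $u$. Put $\phi=e^{\alpha x_1}$. For small $\eps>0$, the maximum of $u^*-u+\eps\phi$ over $T$ is attained at an interior point. There, since $u^*\ge u$ and $F_t\le0$,
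\[
0\le F(x,u,Du-\eps D\phi,D^2u-\eps D^2\phi)=-\eps\,(\alpha^2F_{M_{11}}+\alpha F_{\xi_1})\,\phi+O(\eps^2).
\]
This is impossible for small $\eps$.
\end{proof}

\begin{remark}\label{rem:hopf}
Suppose that constants are supersolutions, and that the strong maximum principle and Hopf's lemma hold. Then \eqref{hopf} is automatic. Indeed, let $x\in\Omega\setminus\conv\{u>u(x)\}$. There is an open half-space $V$ with $x\in\partial V$ and $u\le u(x)$ in $V\cap\Omega_0$. This convex set lies in $\Omega$ and reaches $\partial\Omega_0$. So $u<u(x)$ in it, and $Du(x)\ne0$.

This applies to $W$-capacitary potentials. They are continuous up to the boundary, of class $C^{1,\alpha}_{\rm loc}$ by \cite{Tol}, and hence smooth where $Du\ne0$. The strong maximum principle and Hopf's lemma follow from weak comparison with the barriers $\eps(e^{-\alpha|x-x_0|^2}-e^{-\alpha r^2})$. By homogeneity, these are subsolutions in $\{r/2<|x-x_0|<r\}$ for large $\alpha$ and all $\eps>0$.
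\end{remark}

\section{The counterexample}

In this section we assume that (a) fails, so that $\Gamma''(0)<0$ for some ruling. After a rigid motion and a translation of $u$, we have $x(0)=0$ and $t=0$, and points are written as $x=(z,w,y)=ze+w+y\nu$.

\subsection{Construction of a hypersurface with a zero-curvature point}

\begin{lemma}\label{approx}
There are a smooth closed convex hypersurface $\Sigma\subset U$ through the origin, a neighborhood $V$ of $\Sigma$, and functions $v_\eps$ on $V$, smooth in $(x,\eps)$ for small $|\eps|$, with the following properties.
\begin{enumerate}
\item $\{v_0=0\}=\Sigma$, $v_0>0$ on the inner side, $Dv_\eps\ne0$ and $v_\eps(0)=0$.
\item $F[v_\eps]$ is the product of $v_\eps^{10}$ and a smooth function of $(x,\eps)$.
\item The least principal curvature $\kappa_\eps(x)$ of the level sets of $v_\eps$ is smooth near $(x,\eps)=(0,0)$. Moreover, $\kappa_\eps(0)=\eps$, and $\kappa_0(x)\ge c|x|^2$ in $V$ for some $c>0$.
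\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof.]
We use Legendre coordinates with $l=1$. For a small $\mu>0$, prescribe near the origin the Cauchy data
\begin{equation}\label{data}
h(z,\eta,0)=-\tfrac12R(z)[\eta]+\mu\Bigl(\frac{z^4}{12}+\frac{z^2|\eta|^2}{2}\Bigr),\qquad
h_t(z,\eta,0)=q(z)+\ip{b(z)}{\eta}.
\end{equation}
On $t=0$ we then have $h_{zz}=\mu(z^2+|\eta|^2)$ and $h_{zzt}=0$. If $\E[h]=0$ on $t=0$, then $h_{tt}(z,0,0)$ is determined by \eqref{data}, and it is a smooth function of $(z,\mu)$. For $\mu=0$, comparing \eqref{leg1} and \eqref{leg2} with \eqref{ruling} gives
\[
\E[h](z,0,0)=h_{tt}(z,0,0)+\Gamma(z).
\]
Hence $h_{zztt}(0)=-\Gamma''(0)+O(\mu)$. Fix $\mu>0$ such that this is positive. By Taylor's formula in $t$, every smooth $h$ that satisfies \eqref{data}, and $\E[h]=0$ on $t=0$, obeys
\begin{equation}\label{hzz}
h_{zz}\ge c\,(z^2+|\eta|^2+t^2)\qquad\text{near the origin}.
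\end{equation}

The first datum in \eqref{data} describes a graph $y=f_0(z,w)$. Here $f_0(0)=0$, $Df_0(0)=0$, $D^2f_0(0)=0\oplus R(0)^{-1}$, and $D^2f_0>0$ in a punctured neighborhood of the origin. We close it up as follows. Let $r>0$ be small. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,r^2]$, has $\chi'>0$ on $(r^2,\infty)$, and has $\chi(4r^2)>2r$. On $\{|x|\le2r\}\subset U$, put
\[
\Phi_\eps(x)=f_0(z,w)+\tfrac\eps2z^2-y+\chi(|x|^2).
\]
The function $\Phi_0$ is convex, takes negative values, and is positive for $|x|=2r$. Thus $\Sigma_\eps=\{\Phi_\eps=0\}$ is a smooth family of closed hypersurfaces for small $|\eps|$, and $\Sigma=\Sigma_0$ is convex. In $\{|x|\le r\}$ it is the graph of $f_0$, and elsewhere $D^2\Phi_0>0$. So $\Sigma$ is positively curved except at the origin.

Let $d$ be the signed distance to $\Sigma_\eps$, positive inside, and set $v_\eps=\sum_{j=1}^{11}g_jd^j$. The $g_j$ are functions on $\Sigma_\eps$, extended to be constant along normals. Choose $g_1>0$, smooth in $(x,\eps)$, such that $v_0$ has the data \eqref{data} near the origin. By \eqref{H}, the condition $F[v_\eps]=0$ on $\Sigma_\eps$ determines $g_2$. For $1\le j\le9$, the condition $\partial_d^jF[v_\eps]=0$ on $\Sigma_\eps$ is a linear equation for $g_{j+2}$. Its coefficient is positive by ellipticity, and its other terms involve only $g_1,\dots,g_{j+1}$. This defines $v_\eps$, and gives (1) and (2).

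The least curvature at the origin equals $\eps$ and is simple, so it is smooth nearby. Near the origin, $\kappa_0$ is comparable to $h_{zz}$. Now (3) follows from \eqref{hzz} and the positive curvature of $\Sigma\setminus\{0\}$, after shrinking $V$.
\end{proof}

\subsection{Construction of a solution with a negative curvature point}

Let $\delta>0$ be small, let $|\eps|\le\delta^3$, and put $\Omega^\eps=\{x\in V:|v_\eps|<\delta\}$. On $\partial\Omega^\eps$ we have $|x|\ge c\delta$, so $\kappa_\eps\ge c\delta^2-C\delta^3>0$ there. Hence $\Omega^\eps$ is a convex ring with smooth, positively curved boundaries. Since $\partial_\eps\kappa_\eps=1$ at $(0,0)$, we also have
\begin{equation}\label{pos}
\kappa_\eps\ge\eps/2\quad\text{in }\Omega^\eps,\qquad\text{if }\eps\ge0 .
\end{equation}

\begin{lemma}\label{exact}
For small $\delta$ and $|\eps|\le\delta^3$, there is a solution $u_\eps\in C^{2,1/2}(\overline{\Omega^\eps})$ of \eqref{eq} such that $u_\eps=v_\eps$ on $\partial\Omega^\eps$ and $\|u_\eps-v_\eps\|_{C^{2,1/2}}\le\delta^4$. It depends continuously on $\eps$, after a smooth identification of the rings.
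\end{lemma}

\begin{proof}[\bf Proof.]
Write $F[v_\eps+\phi]=F[v_\eps]+\Lin\phi+\mathcal Q(\phi)$, where $\Lin$ is the linearization at $v_\eps$. The ellipticity constants of $\Lin$, and the $C^1$ norms of its coefficients, are controlled independently of $\delta$ and $\eps$. Its zero order coefficient is nonpositive. So the Dirichlet problem for $\Lin$ is uniquely solvable, and $\|\phi\|_\infty\le C\|\Lin\phi\|_\infty$ if $\phi=0$ on the boundary \cite[Theorems 3.7 and 6.14]{GT}. Interior and boundary Schauder estimates on balls of radius comparable to $\delta$ then give
\[
\|\phi\|_{C^{2,1/2}}\le C\delta^{-3}\|\Lin\phi\|_{C^{0,1/2}} .
\]
By Lemma~\ref{approx}(2), $\|F[v_\eps]\|_{C^{0,1/2}}\le C\delta^9$. On the ball $\|\phi\|_{C^{2,1/2}}\le\delta^4$ we have $\mathcal Q(0)=0$ and
\[
\|\mathcal Q(\phi)-\mathcal Q(\tilde\phi)\|_{C^{0,1/2}}\le C\delta^4\|\phi-\tilde\phi\|_{C^{2,1/2}} .
\]
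Therefore the map $\phi\mapsto-\Lin^{-1}(F[v_\eps]+\mathcal Q(\phi))$ sends this ball into the ball of radius $C\delta^5$, with Lipschitz constant $C\delta$. For small $\delta$ it has a unique fixed point. The contraction is uniform in $\eps$, so the fixed point is continuous in $\eps$.
\end{proof}

\begin{proposition}\label{necessity}
If \textup{(a)} fails, then \textup{(b)}, \textup{(c)} and \textup{(d)} all fail.
\end{proposition}

\begin{proof}[\bf Proof.]
For small $\delta$, $u_\eps$ has no critical points. Hence $|u_\eps|<\delta$ in $\Omega^\eps$, and $u_\eps$ is admissible. The least curvature of its level sets differs from $\kappa_\eps$ by $O(\delta^4)$. Let $\underline\kappa(\eps)$ be its minimum over $\overline{\Omega^\eps}$. By Lemma~\ref{approx}(3) and \eqref{pos},
\[
\underline\kappa(-\delta^3)<0<\underline\kappa(\delta^3).
\]
The first inequality says that $u_{-\delta^3}$ is not quasiconcave. So (b) fails, and (d) fails by Lemma~\ref{comp}. By continuity, $\underline\kappa(\eps)=0$ for some $\eps$. The second fundamental form of the level sets of this $u_\eps$ is nonnegative, definite near $\partial\Omega^\eps$, and singular at some interior point. So (c) fails.
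\end{proof}

\section{Convexity of the level sets}

In this section we assume (a).

\subsection{The constant rank theorem}

\begin{proposition}\label{micro}
Statement \textup{(c)} holds.
\end{proposition}

\begin{proof}[\bf Proof.]
The solution $u$ is smooth by \cite[Lemma 17.16]{GT}. Let $k$ be the minimal rank. The set where the rank equals $k$ is closed, and we show that it is open. We may assume $l=n-1-k\ge1$. Near a point of this set, take Legendre coordinates with $z\in\R^l$ and $\eta\in\R^k$. The matrix $S=h_{zz}$ is nonnegative and vanishes at the given point $Y_0=(z_0,\eta_0,t_0)$. We must prove that $S\equiv0$ near $Y_0$.

Write $\E[h]=G(j^2h)$, where $j^2h=(z,\eta,t,h,Dh,D^2h)$, and let $\Lin$ be the linearization of $\E$ at $h$. For a unit vector $\theta\in\R^l$, differentiating the equation twice gives
\begin{equation}\label{twice}
0=\Lin(S[\theta])+D^2G(j^2h)\bigl[\partial_\theta j^2h\bigr].
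\end{equation}
Fix $Y_1=(z_1,\eta_1,t_1)$ near $Y_0$, and put
\[
\hat h(z,\eta,t)=h(z_1,\eta,t)+\ip{h_z(z_1,\eta,t)}{z-z_1}.
\]
This function is affine in $z$, so Lemma~\ref{affine} gives
\[
0\le\partial_\theta^2\,\E[\hat h]=D^2G(j^2\hat h)\bigl[\partial_\theta j^2\hat h\bigr]\qquad\text{at }Y_1 .
\]
At $Y_1$, the derivatives of $h$ and $\hat h$ of order at most three agree, except those containing at least two $z$-derivatives. For $h$ the latter are entries of $S$ and $DS$, and for $\hat h$ they vanish. Hence \eqref{twice} yields, in a neighborhood of $Y_0$,
\begin{equation}\label{ineq}
\Lin_0(S[\theta])\le C(|S|+|DS|),
\end{equation}
where $\Lin_0$ is the second order part of $\Lin$.

Choose a basis $A_1,\dots,A_N$ of the symmetric $l\times l$ matrices that consists of positive definite matrices, and put $\phi_j=\tr(A_jS)$. Since $S\ge0$, each $\phi_j$ is comparable to $|S|$. Also $\sum|D\phi_j|^2$ is comparable to $|DS|^2$. Diagonalizing $A_j$, we see from \eqref{ineq} that $\Lin_0\phi_j\le C(|S|+|DS|)$. Consequently, on $\{S\ne0\}$, the function $\psi=\sum_j\phi_j^{3/4}$ satisfies
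\[
\Lin_0\psi\le C|S|^{-1/4}(|S|+|DS|)-c|S|^{-5/4}|DS|^2\le C|S|^{3/4}\le C\psi .
\]
Suppose that $S$ does not vanish identically near $Y_0$. Then $\{S\ne0\}$ contains a ball with a zero $Y_2$ of $S$ on its boundary. By Hopf's lemma \cite[Lemma 3.4]{GT}, $\psi(Y)\ge c|Y-Y_2|$ along the inner normal. But $S$ is smooth and nonnegative, so $|S|=O(|Y-Y_2|^2)$ and $\psi=O(|Y-Y_2|^{3/2})$. This is a contradiction.
\end{proof}

\subsection{The quasiconcave envelope}

\begin{proposition}\label{macro}
Let $u$ be an admissible subsolution, and let $\varphi\in C^1$ touch $u^*$ from above at $\bar x\in\Omega$. Then $D\varphi(\bar x)\ne0$. If $\varphi\in C^2$, then $F[\varphi](\bar x)\ge0$.
\end{proposition}

\begin{proof}[\bf Proof.]
\emph{Step 1: the contact points.} Let $t=u^*(\bar x)\in(t_0,t_1)$. The point $\bar x$ is not in the open convex set $\conv\{u>t\}$. So there is a unit vector $\nu$ such that $u\le t$ wherever $\ip{\nu}{x-\bar x}\le0$. A point with $u=t$ and $\ip{\nu}{x-\bar x}<0$ would be a local maximum, contrary to \eqref{hopf}. Since $\bar x\in C_t$, it follows that $\bar x$ is a convex combination of points of the hyperplane $\Pi=\bar x+\nu^\perp$ at which $u=t$. By \eqref{hopf}, at each of them $Du$ is a positive multiple of $\nu$, and $D^2u\le0$ on $\nu^\perp$.

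Let $x\in\Pi\cap C_t$ and $q>0$. We say that $(q,M)$ is \emph{attained} at $x$ if the following holds. For every $\zeta\in\R^n$, with $\tau=\ip{\nu}{\zeta}/q$, there is a $C^2$ curve $c(\eps)$, $|\eps|$ small, such that
\[
c(0)=x,\qquad c'(0)=\zeta,\qquad c(\eps)\in C_{t+\eps\tau},\qquad \ip{\nu}{c''(0)}\le-qM[\zeta].
\]
This property is preserved when $M$ decreases. Fix $\delta>0$. Call $x$ \emph{good} if some attained pair satisfies
\[
M\le0\ \text{ on }\nu^\perp,\qquad \D(x,t,\nu/q,M)<\delta .
\]
The contact points above are good: take $q=1/|Du|$, $M=D^2u$, and curves with $u(c(\eps))=t+\eps\tau$.

\emph{Step 2: the good points form a convex set.} Let $x_0$ and $x_1=x_0+s_1e$ be good, where $|e|=1$ and $s_1>0$, with pairs $(q_i,M_i)$. Put $s_0=0$. After decreasing $M_i$ slightly, we may assume that $M_i<0$ on $\nu^\perp$. Let $q(s)$ be affine with $q(s_i)=q_i$. The quadratic form
\[
(z,w,\tau)\longmapsto-q_iM_i[ze+w+q_i\tau\nu]-2q'z\tau,\qquad w\in E,
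\]
is positive definite in $(z,w)$. Its minimum over $z$ can therefore be written as
\begin{equation}\label{minz}
|w+\tau b_i|_{R_i}^2+\gamma_i\tau^2,\qquad R_i>0 .
\end{equation}
Interpolate $b_i,R_i,\gamma_i$ by affine functions of $s\in[0,s_1]$, and define $\tilde M(s)$ by
\[
-q\tilde M[ze+w+q\tau\nu]=|w+\tau b|_R^2+2q'z\tau+\gamma\tau^2 .
\]
Then $\tilde M(s)\le0$ on $\nu^\perp$, and $\tilde M(s_i)\ge M_i$. So the defect $\Gamma(s)+\gamma(s)$ of $\tilde M(s)$ is less than $\delta$ at both endpoints. By (a), it is less than $\delta$ on $[0,s_1]$.

It remains to show that $(q(s),\tilde M(s))$ is attained at $x_0+se$. Put $\lambda_1=s/s_1$ and $\lambda_0=1-\lambda_1$. Given $\zeta=ze+w+q\tau\nu$, let
\[
w_i=R_iR^{-1}(w+\tau b)-\tau b_i ,
\]
where $q,b,R$ are evaluated at $s$. Then
\[
\sum\lambda_iw_i=w,\qquad \sum\lambda_i|w_i+\tau b_i|_{R_i}^2=|w+\tau b|_R^2 .
\]
Let $z_i$ realize the minimum \eqref{minz} for $(w_i,\tau)$, and let $c_i$ be a curve at $x_i$ for the vector $\zeta_i=z_ie+w_i+q_i\tau\nu$. Put $\bar z=\sum\lambda_iz_i$, $\mu=(z-\bar z)/s_1$ and
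\[
c(\eps)=(\lambda_0-\mu\eps)\,c_0(\eps)+(\lambda_1+\mu\eps)\,c_1(\eps).
\]
For $0<s<s_1$ and small $|\eps|$, this point lies in $C_{t+\eps\tau}$. Moreover, $c'(0)=\sum\lambda_i\zeta_i+\mu s_1e=\zeta$, and
\begin{align*}
\ip{\nu}{c''(0)}&=\sum\lambda_i\ip{\nu}{c_i''(0)}+2\mu\tau(q_1-q_0)\\
&\le|w+\tau b|_R^2+\gamma\tau^2+2q'\bar z\tau+2q'(z-\bar z)\tau=-q\tilde M[\zeta].
\end{align*}

\emph{Step 3: conclusion.} By Steps 1 and 2, $\bar x$ is good, say with the pair $(q,M)$. For each of the corresponding curves, $\varphi(c(\eps))\ge u^*(c(\eps))\ge t+\eps\tau$, with equality at $\eps=0$. The first derivative gives $D\varphi(\bar x)=\nu/q\ne0$. If $\varphi\in C^2$, the second derivative gives $D^2\varphi(\bar x)\ge M$, so the defect of $\varphi$ at $\bar x$ is less than $\delta$. Since $\delta$ is arbitrary, $F[\varphi](\bar x)\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}[\bf Proof of Theorem \ref{T1}.]
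If (a) fails, Proposition~\ref{necessity} and its proof give all the negative statements. Assume (a). Propositions~\ref{micro} and \ref{macro} give (c) and (d).

Let $u$ be an admissible solution. At an interior maximum point of $u^*-u$, the function $u$ plus a constant touches $u^*$ from above. So $Du\ne0$ there by Proposition~\ref{macro}. Lemma~\ref{comp} gives $u^*=u$, which is (b). The sets $\{u>t\}$ are now convex, so \eqref{hopf} shows that $Du\ne0$ in $\Omega$. A compact level set has a point where all principal curvatures are positive. Since $\Omega$ is connected, (c) shows that they are positive everywhere.
\end{proof}

\begin{remark}
For a fully nonlinear equation $F(D^2u)=0$ in the plane, define $\psi(\sigma)$ by $F\bigl(\sigma(e\otimes\nu+\nu\otimes e)+\psi\,\nu\otimes\nu\bigr)=0$. Then $\Gamma=q^3\psi(-q'/q^2)$. So the ring property holds if and only if $2\sigma^2\psi''-3\sigma\psi'+3\psi\ge0$ in every orthonormal frame.
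\end{remark}

\section{Capacities and nonhomogeneous equations}

\subsection{The condition for quasilinear equations}

Consider an equation $\tr(aD^2u)=\Lambda$, where $a>0$ and $\Lambda$ depend on $(x,u,Du)$. At $\xi=\nu/q$, decompose
\[
\frac{a}{a[\nu]}=\Bigl(\nu+\frac mq\Bigr)\otimes\Bigl(\nu+\frac mq\Bigr)+\frac{A}{q^2},\qquad m\perp\nu,\quad A\nu=0 .
\]
Here $A>0$ on $\nu^\perp$. Write $m=m_ee+m_E$ with $m_E\in E$, and let $A_E$ be the restriction of the form $A$ to $E$. Since $\D=q^3(\Lambda-\tr(aM))/a[\nu]$, formula \eqref{ruling} gives
\begin{equation}\label{quasi}
\Gamma=|b+m_E|_R^2+\tr(A_ER^{-1})+\Gamma_0,\qquad
\Gamma_0=2q'm_e+\frac{q^3\Lambda}{a[\nu]} .
\end{equation}
Multiplying $R$ by a large constant, we see that (a) forces $\Gamma_0$ to be convex.

We use two elementary facts. First, $|b|_R^2=\sup_\eta(2\ip{b}{\eta}-R[\eta])$ is convex when $b$ and $R$ are affine. Second, let $E\neq\{0\}$, let $A_0>0$ be constant, and let $\phi(s)>0$ be smooth. Then
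\begin{equation}\label{fact}
\phi^2\tr(A_0R^{-1})\ \text{is convex for all affine }R>0\iff\phi\ \text{is convex}.
\end{equation}
Indeed, $\phi^2|a|_R^2$ is the supremum of $2\phi\ip{a}{\eta}-R[\eta]$ over all $\eta$ with $\ip{a}{\eta}\ge0$, and $A_0$ is a sum of matrices $a\otimes a$. This proves one direction. For the other, take $R=\lambda(s)\,\mathrm{Id}$, where $\lambda$ is the tangent line to $\phi$ at $s_0$. Then $(\phi^2/\lambda)''=2\phi''$ at $s_0$.

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}[\bf Proof of Theorem \ref{T2}.]
By Remark~\ref{rem:hopf}, the potentials are admissible solutions of $\dv(D_\xi W(x,Du))=0$. Conversely, a classical solution with constant boundary values becomes the potential after an affine change of $u$. So by Theorem~\ref{T1} we must decide when (a) holds. Put
\[
N=W^{1/p},\qquad v=D_\xi\log N,\qquad \Theta=\frac{\dv_x(D_\xi W)}{p(p-1)W}.
\]
Then $\ip{v}{\xi}=1$, so $v(x,\nu)=\nu+\mu$ with $\mu\perp\nu$. With all coefficients evaluated at $(x(s),\nu)$, the terms of \eqref{quasi} are
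\begin{equation}\label{Wterms}
m=q\mu,\qquad A=\frac{q^2D_\xi^2N}{(p-1)N},\qquad \Gamma_0=2qq'\mu_e-q^2\Theta .
\end{equation}

\emph{Step 1: the form of $v$.} Assume (a). Since $W$ is even, $\Gamma_0$ changes sign when $\nu$ is replaced by $-\nu$. Hence $\Gamma_0$ is affine for every affine $q>0$. Now
\[
\Gamma_0''=2q'^2(2\mu_e'-\Theta)+2qq'(\mu_e''-2\Theta')-q^2\Theta'' .
\]
Thus $\Theta=2\mu_e'$ and $\mu_e''=2\Theta'=4\mu_e''$, so $\Theta'=0$. Next, take $R=\mathrm{Id}$ and let $b$ be an arbitrary constant vector. Convexity of $\Gamma$ forces $(q\mu_E)''=0$ for every affine $q>0$, so $\mu_E'=0$. We have shown that $\Theta$ is constant on each hyperplane orthogonal to $\xi$, and that $\partial_ev=\frac12\Theta e$ for all $e\perp\xi$. Therefore
\begin{equation}\label{PB}
v(x,\xi)=P(\xi,d)+B(\xi,d)\,x,\qquad \Theta=2B,\qquad d=\ip{x}{\xi}.
\end{equation}
Here $P$ and $B$ are smooth on the open cone $\mathcal O=\{(\xi,\ip{x}{\xi}):x\in U,\ \xi\ne0\}\subset\R^{n+1}$.

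\emph{Step 2: integration.} Let $\varpi$ be the $1$-form on $\mathcal O$ with coefficient vector $(P,B)$. Its restriction to the hyperplane $\Pi_x=\{d=\ip{x}{\xi}\}$ is the differential of $\log N(x,\cdot)$. So, at any point of $\mathcal O$, the exterior derivative of $\varpi$ vanishes on every $\Pi_x$ through that point. The linear forms defining these hyperplanes span a space of dimension $n\ge3$. A $2$-form divisible by three independent $1$-forms is zero, so $\varpi$ is closed.

The cone $\mathcal O$ is homotopy equivalent to $\mathbb S^{n-1}$, hence simply connected. So $(P,B)=D\log H$ for a function $H>0$. It is homogeneous of degree one, because $\ip{P}{\xi}+Bd=1$. Since $N/H$ does not depend on $\xi$, we obtain
\begin{equation}\label{Wform}
W(x,\xi)=\vartheta(x)\,H(\xi,\ip{x}{\xi})^p .
\end{equation}

Conversely, suppose that \eqref{Wform} holds, and define $(P,B)=D\log H$. Then $v=P+Bx$. Along a ruling, $\mu_E$ and $q^{-2}A_E$ are constant, and $\mu_e'=B$ is constant. If $\Theta=2B$, then $\Gamma_0$ is affine, and $\Gamma$ is convex by \eqref{fact}. Hence (a) is equivalent to \eqref{Wform} together with $\Theta=2B$.

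\emph{Step 3: the equation for the weight.} Assume \eqref{Wform}. Differentiating $\ip{P}{\xi}+Bd=1$ with respect to $d$, we find $\dv_xv=(n-1)B$. Also $D_\xi W=pWv$ and $D_x\log W=D\log\vartheta+pB\xi$. Thus
\[
(p-1)\Theta=\ip{v}{D\log\vartheta}+(p+n-1)B ,
\]
and $\Theta=2B$ becomes
\[
\ip{v}{D\log\vartheta}=(p-n-1)B .
\]
As $\xi$ varies, $v(x,\xi)$ points in every direction. So for $p=n+1$ this equation says that $\vartheta$ is constant, which is case (iii). If $p\ne n+1$, write $\vartheta=\rho^{p-n-1}$. The equation becomes
\begin{equation}\label{rho1}
\ip{P}{D\rho}+B\bigl(\ip{x}{D\rho}-\rho\bigr)=0\qquad\text{whenever }\ip{x}{\xi}=d .
\end{equation}
Regard $H$ as a function of $\ell=(\xi,-d)$, and extend $\rho$ to be homogeneous of degree one in $X$. Then \eqref{rho1} reads
\begin{equation}\label{rho2}
\ip{D\rho(X)}{DH(\ell)}=0\qquad\text{whenever }\ip{X}{\ell}=0 .
\end{equation}
This holds in cases (i) and (ii). It remains to show that there are no other solutions.

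\emph{Step 4: solution of \eqref{rho2}.} The argument is a smooth, local form of the Blaschke--Kakutani characterization of ellipsoids. If $\rho$ is affine on $U$, we are in case (i). Otherwise, $D^2\rho(x)\ne0$ on a ball $U'\subset U$.

Differentiating \eqref{rho1} in $x$ along $\xi^\perp$ shows that $D^2\rho(x)v$ is parallel to $\xi$. For fixed $x$, the vectors $Nv=D_\xi N$ sweep out the dual unit sphere of the norm $N(x,\cdot)$, and its normal at $Nv$ is $\xi$. So the quadratic form $D^2\rho(x)$ is constant on this sphere. For $x\in U'$ the constant is nonzero. Hence the sphere is an ellipsoid, and $H^2$ is a quadratic form on $X^\perp$.

If the hyperplane corresponding to $\ell$ meets $U'$, the cubic form $D^3(H^2)(\ell)$ therefore vanishes on infinitely many hyperplanes $X^\perp$. So it is zero. On the connected open set of such $\ell$, we get $H(\ell)^2=\ip{Q\ell}{\ell}$ for a fixed symmetric matrix $Q$. For every $x\in U$, this set meets $X^\perp$ in a nonempty open subset. Thus \eqref{rho2} gives
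\[
Q\,D\rho(X)=\lambda(X)\,X\qquad\text{for all }x\in U .
\]

Suppose that $Qk=0$ with $k\ne0$. For $x\in U'$, $Q$ is positive definite on $X^\perp$. So $k$ spans the kernel of $Q$, and $\ip{k}{X}\ne0$. It follows that $\lambda=0$ and that $D\rho$ is parallel to $k$. By Euler's identity, $\rho$ is then a multiple of $\ip{k}{X}$ on $U'$, contrary to $D^2\rho\ne0$.

Hence $Q$ is invertible. Euler's identity gives $\rho=\lambda\ip{Q^{-1}X}{X}$, so
\[
D\log\rho=\frac{Q^{-1}X}{\ip{Q^{-1}X}{X}},\qquad \rho^2=c\,\ip{Q^{-1}X}{X}\quad\text{on }U .
\]
The Hessian of this function $\rho$ vanishes nowhere. So the preceding argument applies with $U'=U$, and $H^2=\ip{Q\ell}{\ell}$ everywhere. This is case (ii).
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\begin{proof}[\bf Proof of Theorem \ref{T3}.]
Here $a=D^2L$, $\Lambda=0$ and $m=m(\nu,q)$. Assume (a). Then $\Gamma_0''=2q'^3\,\partial_q^2m_e\ge0$ for both signs of $q'$. Hence $m=m_0(\nu)+q\,m_1(\nu)$.

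Let $\sigma(\xi)=\ip{\xi}{DL}-L=L^*(DL(\xi))$, where $L^*$ is the Legendre transform. Then $D\sigma=a\xi$. By superlinearity, $\sigma$ increases strictly from $0$ to $\infty$ along each ray. So the level set $\{\sigma=c\}$ has the form $\{\nu/q_c(\nu):|\nu|=1\}$, where $q_c$ is smooth and decreases to $0$ as $c\to\infty$. Its normal $q_c\nu+\nabla q_c$, with $\nabla$ the spherical gradient, is parallel to $a\nu$. This means that
\[
\nabla q_c=m_0+q_c\,m_1 .
\]
Thus $\nabla\log(q_c-q_{c'})=m_1$ for $c<c'$, and all these differences are proportional to one function. Letting $c'\to\infty$, we see that the functions $q_c$ are proportional to each other. So $\sigma$ is a function of $H(\xi)=|\xi|\,q_1(\xi/|\xi|)$. The same is true of $L(\xi)=\int_0^1s^{-2}\sigma(s\xi)\,ds$. Hence $L=\Psi(H)$, and $H$ is convex because $L$ is.

Now let $L=\Psi(H)$ and $\beta(r)=\Psi'(r)/(r\Psi''(r))$. Since $a=\Psi''DH\otimes DH+\Psi'D^2H$, we have
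\[
m=q\Bigl(\frac{DH(\nu)}{H(\nu)}-\nu\Bigr),\qquad
A=q^2\beta\Bigl(\frac{H(\nu)}q\Bigr)\frac{D^2H(\nu)}{H(\nu)} .
\]
So $m_E$ and $\Gamma_0$ are affine in $s$, and (a) holds if $n=2$. Let $n\ge3$. We may choose $b=-m_E$, so by \eqref{fact} condition (a) is equivalent to the convexity of $q\sqrt{\beta(H(\nu)/q)}$ in $q$. This is equivalent to the convexity of $\sqrt\beta$.
\end{proof}

\begin{remark}
For the equation $\Delta_{p_1}u+\Delta_{p_2}u=0$ with $1<p_1<p_2$, we have
\[
\beta=\frac{1+r^\theta}{p_1-1+(p_2-1)r^\theta},\qquad \theta=p_2-p_1 .
\]
Here $\sqrt\beta$ is a convex decreasing function of $r^\theta$, with nonzero slope at $0$. So for $n\ge3$ the ring property holds if and only if $p_2-p_1\le1$.
\end{remark}

\subsection{Proof of Theorem \ref{T4}}

\begin{proof}[\bf Proof of Theorem \ref{T4}.]
We use the projective model $U=\{1+K|x|^2>0\}$, in which geodesic and Euclidean convexity agree. With $\rho=\sqrt{1+K|x|^2}$, the inverse metric and the Hessian are
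\[
G=\rho^2(\mathrm{Id}+Kx\otimes x),\qquad
\nabla^2u=D^2u+K\rho^{-2}(x\otimes Du+Du\otimes x).
\]
Along a ruling, write $x=se+w_0+d\nu$ with $w_0\in E$, and put $c^2=1+Kd^2$. Then $G[\nu]=\rho^2c^2$, and $r=|\nabla u|=c\rho/q$. For \eqref{iso},
\[
a=\beta G+(1-\beta)\frac{G\nu\otimes G\nu}{G[\nu]},\qquad \Lambda=g-\frac{2Kd\rho^2}{q}.
\]
It follows that
\[
m=\frac{Kd\,q}{c^2}\,(se+w_0),\qquad
A_E=q^2\beta(r)A_0,\qquad A_0=\frac1{c^2}\Bigl(\mathrm{Id}+\frac{K}{c^2}\,w_0\otimes w_0\Bigr),
\]
and
\[
\Gamma_0=q\,\frac{g(t,r)}{r^2}-\frac{2Kd}{c^2}\,q\,(q-sq').
\]
The vector $m_E$ is affine and $A_0$ is constant. The last term of $\Gamma_0$ is affine, because $q-sq'$ is constant. Take $b=-m_E$, and multiply $R$ by a large or by a small constant. By \eqref{quasi} and \eqref{fact}, (a) holds if and only if $q\,\omega(r)$ is convex along all rulings, for $\omega=g/r^2$ and, when $n\ge3$, for $\omega=\sqrt\beta$.

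Since $qr=c\rho$ and $q''=0$, we have $qr''+2q'r'=c\rho''$. Therefore
\[
\bigl(q\,\omega(r)\bigr)''=q\,\omega_{rr}\,r'^2+c\,\rho''\,\omega_r,\qquad
\rho''=K\,\frac{c^2+K|w_0|^2}{\rho^3}.
\]
The factor multiplying $K$ is positive. At a given point, the values $r>0$ and $r'\in\R$ can be prescribed freely by the choice of $q$. So convexity along all rulings is equivalent to $\omega_{rr}\ge0$ and $K\omega_r\ge0$.
\end{proof}

\end{document}
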